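\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Representation embeddings and the tame--wild dichotomy for Artin algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gr}{gr}
\newcommand{\mm}{\mathfrak m}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\XX}{\mathcal X}
\newcommand{\II}{\mathcal I}
\newcommand{\xy}{\langle x,y\rangle}

\begin{document}
\maketitle

\begin{abstract}
A generic module is an indecomposable module of infinite length that has finite length over its endomorphism ring. We prove that every Artin algebra $A$ is either tame or wild, and not both. In the tame case there are only finitely many generic modules of each endolength, and almost all indecomposables of bounded endolength lie in finitely many one-parameter families. In the wild case some generic module has an endomorphism ring without a polynomial identity. If $A$ is wild and finite-dimensional over an arbitrary field $k$, there is also a representation embedding $\Mod K\xy\to\Mod A$ for a finite extension $K$ of $k$. This extends Drozd's theorem to all Artin algebras and proves a conjecture of Crawley-Boevey.
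\end{abstract}

\section{Introduction}

Drozd's theorem divides the finite-dimensional algebras over an algebraically closed field into tame and wild ones. We prove this dichotomy for all Artin algebras. These include algebras over imperfect fields and all finite rings.

Section 2 collects the results that we quote and describes a class of matrix problems. These problems can be reduced without lifting any division ring modulo a radical.

Section 3 deals with wildness. We determine the problems over a semisimple ring that are not wild. From this we derive an inequality that holds in every problem that is not wild.

Section 4 contains the main argument. The extensions between two one-parameter families are governed by a module over a polynomial ring in two variables. The Artin--Rees lemma and the inequality force the relevant part of this module to have finite length. This replaces the explicit critical configurations of the classical proof. The induction runs over endolength and Loewy length, so it also applies to infinite-dimensional modules.

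The dichotomy is stated and proved in section 5, where we also discuss its history. Section 6 treats algebras over a field. There we show that wildness is equivalent to the existence of a representation embedding in the sense of Bongartz \cite{Bo}.

\section{Basic material}

\subsection{Notation and quoted results}

Throughout, $k$ is a commutative local artinian ring with maximal ideal $\mm$ and residue field $\kappa$. Every Artin algebra is a finite product of algebras over such rings. We write $|U|$ for the length of a $k$-module $U$. Modules are right modules, endomorphisms act on the left, and $k$ acts centrally on all bimodules. By $\Add X$ we denote the direct summands of arbitrary direct sums of copies of $X$. The \emph{endolength} of a module is its length over its endomorphism ring.

An additive functor is a \emph{representation equivalence} if it is full and dense and its kernel is a nilpotent ideal. It is a \emph{representation embedding} if it is exact, preserves indecomposability and reflects isomorphism classes.

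An \emph{order} $\Gamma$ is a finite product of finitely generated $\kappa$-algebras, each of which is hereditary, noetherian, prime, not artinian, and finite over its centre. By Noether normalization we can fix a central element $z$ such that $\Gamma$ is free of finite rank over $\kappa[z]$. For $0\ne g\in\kappa[z]$ we put $\Gamma_g=\Gamma[g^{-1}]$. Non-zero polynomials over $\kappa$ are taken to be monic, and the same letter denotes a monic lift to $k[z]$.

We use the following known facts.

\begin{enumerate}
\item[(F1)] A module of finite endolength is a direct sum of copies of finitely many indecomposables. These have local endomorphism rings with nilpotent radical \cite[\S4]{CB4}.

\item[(F2)] Let $\Gamma$ be an order. The rings $\Gamma/g\Gamma$ are serial. Finitely generated $\Gamma$-modules that are free over $\kappa[z]$ are projective. The modules of finite length form tubes, and almost all of these are homogeneous \cite{MR,Re}.

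\item[(F3)] Let $B$ be a connected finite-dimensional hereditary $\kappa$-algebra. If its valued graph is Dynkin, then $B$ is representation-finite. If the graph is neither Dynkin nor Euclidean, then $B$ is \emph{strictly wild}. This means that for some finite extension $K/\kappa$ there is a $K\xy$-$B$-bimodule, free of finite rank over $K\xy$, that induces a fully faithful functor $\Mod K\xy\to\Mod B$. See \cite{DR,Ri1} and \cite[\S8]{CB4}.

\item[(F4)] If the graph of $B$ is Euclidean, then $B$ has exactly one generic module \cite{Ri2,CB4}. The universal localization of $B$ at the simple regular modules $S$ of one tube is an order \cite{CB2}. Its modules are the $B$-modules $U$ with $\Hom(S,U)=0=\Ext^1(S,U)$ for these $S$. They include the generic module and all the other tubes.

\item[(F5)] For each $n$ there is a fully faithful functor $\Mod K\langle x_1,\dots,x_n\rangle\to\Mod K\xy$ with $V\mapsto V^{n+2}$. Here $x$ acts as a nilpotent Jordan block, and $y$ acts by a matrix with entries $0,1,x_1,\dots,x_n$. See \cite{Br} and \cite[3.2]{Bo}.

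\item[(F6)] Let $U,V_1,\dots,V_r$ be pairwise non-isomorphic finite-dimensional simple modules over a finitely generated $\kappa$-algebra $T$. Consider the $T$-modules having a submodule in $\Add\bigoplus V_i$ with quotient in $\Add U$. They form a category equivalent to $\Mod B$, where $B$ is the hereditary algebra given by the bimodules $\Ext^1(U,V_i)$. The embedding $\Mod B\to\Mod T$ is induced by a finite-dimensional bimodule that is projective over $B$. The same holds with submodule and quotient interchanged \cite[1.5]{Ri1}.
\end{enumerate}

Let $U$ be an indecomposable module of finite endolength over an order $\Gamma$. By (F1), each $g\in\kappa[z]$ acts on $U$ nilpotently or bijectively. So either $U$ has finite length, or it is one of the finitely many simple modules over $\kappa(z)\otimes_{\kappa[z]}\Gamma$. If $g$ acts nilpotently and the endolength is at most $d$, then $Ug^d=0$. For given $g\neq0$ and $d$ there are only finitely many such $U$.

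\subsection{Matrix problems and their reductions}

The following formalism is that of Crawley-Boevey's lift categories \cite{CB5}, \cite[\S9]{CB4}, written in terms of connections.

\begin{definition}
A \emph{problem} $\PP=(R,H,\delta)$ consists of an Artin $k$-algebra $R$, an $R$-bimodule $H$ of finite length and a $k$-linear derivation $\delta:R\to H$. An \emph{object} $X=(P,\nabla)$ is a projective $R$-module $P$ with a \emph{connection}, that is, an additive map $\nabla:P\to P\otimes_RH$ such that
\[\nabla(xr)=\nabla(x)r+x\otimes\delta r.\]
The object is \emph{finite} if $P$ is finitely generated.
\end{definition}

For objects $X=(P,\nabla)$ and $Y=(Q,\nabla')$ put $H(X,Y)=\Hom_R(P,Q\otimes H)$ and
\[\partial:\Hom_R(P,Q)\to H(X,Y),\qquad \partial f=\nabla'f-(f\otimes1)\nabla .\]
Then $\partial(ff')=(\partial f)f'+f(\partial f')$. We define $\Hom(X,Y)$ as the kernel of $\partial$ and $\Ext(X,Y)$ as its cokernel. Every projective $P$ carries a connection, and all others arise from it by adding an element of $H(X,X)$.

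Let $J=\rad R$. The \emph{top} of $X$ is $\bar X=P/PJ$. The \emph{weight} $\ell(X)$ is the length of $\bar X$ over $\End X$. A direct summand of $X$ has weight at most $\ell(X)$. A morphism that is injective, surjective or bijective on the tops is split injective, split surjective or bijective on the underlying projectives. The problem is \emph{basic} if $R$ is basic and $\delta$ vanishes on a complete set of orthogonal primitive idempotents.

There are two ways to derive a new problem from $\PP$.

\emph{Quotients.} Let $I$ be a nilpotent ideal of $R$, and let $H'$ be a sub-bimodule containing $IH+HI+\delta I$. Then $(R/I,H/H',\delta)$ is a problem.

\emph{Reductions.} Let $H'$ be any sub-bimodule and $X=(P,\nabla)$ a finite object. Put
\[H_X=H'(X,X),\qquad R_X=\{f\in\End_RP\mid \partial f\in H_X\}.\]
The problem $(R_X,H_X,\partial)$ is the \emph{reduction at $X$ along $H'$}. Its ring $R_X$ is the endomorphism ring of $X$ in the quotient problem $(R,H/H',\delta)$.

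\begin{lemma}\label{reduce}
\begin{enumerate}
\item The functor $P\mapsto P/PI$ to a quotient problem is dense and has a nilpotent kernel. If $IH=HI=0$ and $H'=\delta I$, it is full and induces bijections on $\Ext$.
\item The category of the reduction is equivalent to the full subcategory of those objects of $\PP$ that belong to $\Add X$ modulo $H'$. Its $\Ext$-groups are the images of the maps $H'(Y,Y')\to\Ext(Y,Y')$.
\item Suppose $X=\bigoplus X_i$, where the $X_i$ are indecomposable and pairwise non-isomorphic modulo $H'$. Then the reduction is basic. Let $c_i\ge1$ be the weight of $X_i$ modulo $H'$. If the top of an object of the reduction has length $\ell_i$ at the $i$-th idempotent, measured over its endomorphism ring, then its weight in $\PP$ is $\sum c_i\ell_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Projectives and connections lift, and the kernel consists of maps into $QI$. In the special case, $\delta$ is a bimodule map on $I$, and $\partial$ restricts to the surjection $\Hom_R(P,Q\otimes I)\to\Hom_R(P,Q\otimes\delta I)$. Now use the snake lemma.

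2. Send $(Q,\nabla_Q)$ to $Q\otimes_{R_X}P$ with the connection $q\otimes x\mapsto q\otimes\nabla x+(\nabla_Qq)(x)$. Since $P$ is finitely generated, $Q\mapsto Q\otimes X$ identifies the projective $R_X$-modules with $\Add X$ in $(R,H/H',\delta)$. For the same reason
\[\Hom_{R_X}(Q,Q'\otimes H_X)=\Hom_R(Q\otimes P,Q'\otimes P\otimes H').\]
These identifications commute with $\partial$. This gives all the assertions.

3. The top in $\PP$ is $Q\otimes_{R_X}\bar X$. The $i$-th simple left $R_X$-module occurs $c_i$ times in $\bar X$.
\end{proof}

In particular, take $H'=H$ and let the $X_i$ run through the indecomposable projectives, each with some connection. This replaces any problem by an equivalent basic one, without increasing the weights.

\section{Wild problems}

\subsection{The definition}

Let $K$ be a finite extension of $\kappa$. By lifting minimal polynomials step by step, one finds a commutative $k$-algebra $\tilde K$, free of finite rank, with $\tilde K/\mm\tilde K=K$. Put $F=\tilde K\xy$ and $\bar F=K\xy$. For an $F$-module $V$ put $\bar V=V/\mm V$. Every $\bar F$-module is of the form $\bar V$ for some $V$ that is free over $k$. If $k$ is a field, then $F=\bar F$.

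Let $W$ be a finitely generated projective $F^{op}\otimes_kR$-module with an $F$-linear connection. Then $V\otimes_FW$ is an object for every $k$-free $F$-module $V$.

\begin{definition}
A problem is \emph{wild} if for some $F$ and $W$ as above there are additive maps
\[\rho:\Hom(V\otimes_FW,V'\otimes_FW)\to\Hom_{\bar F}(\bar V,\bar V'),\]
defined for all $k$-free $V$ and $V'$, with three properties. They respect composition, they satisfy $\rho(f\otimes1)=\bar f$, and their kernels form a nilpotent ideal.
\end{definition}

Retractions of this kind are implicit in \cite[section 3]{Bo} and explicit in \cite{En}.

\begin{lemma}\label{inherit}
If a quotient or a reduction of $\PP$ is wild, then so is $\PP$.
\end{lemma}

\begin{proof}
For a reduction use $W\otimes_{R_X}P$ and lemma \ref{reduce}. For a quotient, lift $W$ along the nilpotent ideal and then lift its connection. Both steps are possible by projectivity. Now compose $\rho$ with the quotient functor.
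\end{proof}

\subsection{Problems over a semisimple ring}

Let $\PP$ be basic with $R=\prod D_i$ semisimple, and let $e_i$ be the unit of the division ring $D_i$. A left $R$-linear map $\xi:H\to R$ acts on an object by $v\mapsto(1\otimes\xi)\nabla v$. In this way the objects are precisely the modules over a finitely generated $\kappa$-algebra $T$. It is generated by $R$ and symbols $t_\xi$, additive in $\xi$, with the relations
\[t_\xi r=t_{\xi r},\qquad rt_\xi=t_{r\xi}+\xi(\delta r).\]
Here $(\xi r)(h)=\xi(h)r$ and $(r\xi)(h)=\xi(hr)$. As $R$ is semisimple, we have $\Ext=\Ext^1_T$. The \emph{quiver} of $\PP$ has an arrow $j\to i$ whenever $e_iHe_j\ne0$. The algebra $T$ is a product over its connected components.

\begin{lemma}\label{strict}
If $T$ is strictly wild, then $\PP$ is wild.
\end{lemma}

\begin{proof}
The difficulty is that $K\otimes_\kappa R$ need not be semisimple. Let $K_0$ be the separable closure of $\kappa$ in $K$. Choose a surjection of $K_0$-algebras $F_0=K_0\langle x_1,\dots,x_n\rangle\to\bar F$. By (F5) there is a bimodule $N$, free of finite rank over $K\otimes_{K_0}F_0$, that embeds $\Mod(K\otimes_{K_0}F_0)$ fully into $\Mod T$.

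The algebra $R_0=K_0\otimes_\kappa R$ is semisimple, so $F_0^{op}\otimes_\kappa R$ is hereditary. Over this ring, $N$ embeds into $\Hom_{K_0}(R_0,N)\simeq N\otimes_{K_0}R_0$, which is projective. Hence $N$ is projective. Therefore $W=\bar F\otimes_{F_0}N$ is finitely generated projective over $\bar F^{op}\otimes_\kappa R=F^{op}\otimes_kR$.

The module $V\otimes_FW$ is the image of $\bar V\otimes_{K_0}K$ under the full embedding. Thus
\[\Hom(V\otimes W,V'\otimes W)=\Hom_{\bar F}(\bar V,\bar V')\otimes_{K_0}K .\]
Let $\rho$ be the multiplication. Its kernel is nilpotent because $K/K_0$ is purely inseparable.
\end{proof}

\begin{proposition}\label{semisimple}
Suppose $\PP$ is not wild. Then each component of $T$ is a hereditary algebra of Dynkin type, a hereditary algebra of Euclidean type, or an order. Moreover $|e_iH|$ and $|He_i|$ are at most $4|D_i|$.
\end{proposition}

\begin{proof}
We may assume that the quiver is connected. If it has no oriented cycle, loops included, then $\delta=0$ and $T$ is finite-dimensional hereditary. The claim then follows from (F3), lemma \ref{strict} and the list of Dynkin and Euclidean diagrams.

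Suppose there is an oriented cycle, and choose one without repeated vertices. We first show that $T$ has infinitely many finite-dimensional simple modules. Let $U$ be the sum of the $e_iR$ along the cycle, with some connection $\nabla_0$. For each arrow $j\to i$ of the cycle choose $0\neq h_i\in e_iHe_j$. Define $u\in H(U,U)$ by $u(e_j)=e_i\otimes h_i$, and choose $\xi$ with $\xi(h_i)=e_i$ for all these $i$.

For $\lambda$ algebraic over $\kappa$, give $\kappa(\lambda)\otimes_\kappa U$ the connection $\nabla_0+\lambda u$. Then $t_\xi$ acts by a matrix $a+\lambda b$, where $a$ and $b$ do not depend on $\lambda$. The matrix $b$ permutes the $e_i$, so it is not nilpotent. Hence the characteristic polynomial of $a+\lambda b$ is not constant in $\lambda$. So $t_\xi$ has infinitely many eigenvalues on finite-dimensional modules, and there are infinitely many simples.

By (F3), (F6) and lemma \ref{strict}, a finite-dimensional simple module has non-zero extensions with at most four others in each direction. Let $U_i$ be $e_iR$ with some connection. It is simple. So there is a finite-dimensional simple $V$ such that $\Hom$ and $\Ext$ vanish in both directions between $V$ and every $U_i$. The corresponding maps $\partial$ are bijective. With $w_i=|Ve_i|$ this gives
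\[w_i=\sum_j\frac{|e_jHe_i|}{|D_j|}\,w_j=\sum_j\frac{|e_iHe_j|}{|D_j|}\,w_j .\]
The coefficients are integers, so $w_i\ge w_j$ for any two neighbours $i,j$. Hence $w$ is constant. It follows that the quiver is one oriented cycle, and that all its bimodules have dimension one on both sides.

Thus $T$ is a skew polynomial ring if there is one vertex, and the tensor algebra of the cycle otherwise. In both cases it is hereditary and prime, of Gelfand--Kirillov dimension one. A finitely generated prime algebra of Gelfand--Kirillov dimension one is noetherian and finite over its centre \cite{SW}. So $T$ is an order.
\end{proof}

\subsection{An inequality}

\begin{proposition}\label{inequality}
Let $(R,H,\delta)$ be a problem that is not wild. Let $\varepsilon$ be an idempotent with $\delta\varepsilon=0$, and let $I$ be an ideal with $I^n=0$. Suppose that $R/I$ embeds into a finite product of $k$-algebras of length at most $b$, and that $|\varepsilon(R/I)|\le b$. Then
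\[|\varepsilon H/\varepsilon\,\delta(R)|\le 18\,b^4n .\]
The same holds with $\varepsilon$ on the right.
\end{proposition}

\begin{proof}
Put $H^s=\sum_{i+j=s}I^iHI^j$, so that $H^{2n}=0$. Define
\[R_s=\delta^{-1}(H^s),\qquad I_s=I\cap R_s,\qquad M_s=H^s/(H^{s+1}+\delta I_s).\]
The problem $(R_s,H^s,\delta)$ is the reduction at the object $(R,\delta)$ along $H^s$. So its quotient $(R_s/I_s,M_s,\delta)$ is not wild. The $H^s$ induce a filtration of $H/\delta R$ whose factors are quotients of the $M_s$. Therefore
\begin{equation}\label{layers}
|\varepsilon H/\varepsilon\,\delta(R)|\le\sum_{s<2n}|\varepsilon M_s| .
\end{equation}

Consider first a special case. Assume that the problem is basic with division rings of length at most $b$, that $I=J$, and that $\varepsilon=e$ is one of the distinguished primitive idempotents. Then $R_s/I_s$ is a product of division subrings of those of $R/J$. Proposition \ref{semisimple} gives $|eM_s|\le4b$. Since $e\,\delta(R)=\delta(eR)$, we obtain
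\begin{equation}\label{special}
|eH|\le|eR|+8bn .
\end{equation}

In the general case put $R'=R_s/I_s\subseteq R/I$. Its radical has vanishing $b$-th power, its simple factors have length at most $b$, and $|\varepsilon R'|\le b$. So $\varepsilon$ is a sum of at most $b$ primitive idempotents $e$ of $R'$, and each indecomposable projective occurs at most $b$ times in $R'$. Apply (\ref{special}) to the basic version of $(R',M_s,\delta)$. This gives $|eM_s|\le b(b+8b^2)$, and hence $|\varepsilon M_s|\le 9b^4$. Now use (\ref{layers}). The proof on the other side is the same.
\end{proof}

\section{Problems that are not wild}

\subsection{Curves and families}

Let $\PP=(R,H,\delta)$ be basic and not wild. Put $\bar R=R/J$ and $H_s=\sum_{i+j=s}J^iHJ^j$. Let $T$ be the algebra of the quotient problem $(\bar R,H/(H_1+\delta J),\delta)$. Taking tops is a functor $\pi$ to $\Mod T$. By lemma \ref{reduce} it is a representation equivalence on the category of $(R,H/H_1,\delta)$. An object \emph{lies over} a class of $T$-modules if its top belongs to that class.

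Choose one tube for each Euclidean component of $T$. Let $\Gamma$ be the product of the resulting orders from (F4) and of the components that are already orders. Then $\Mod\Gamma$ is a full subcategory of $\Mod T$, closed under extensions.

\begin{definition}
If $\pi$ is full on the objects of $\PP$ that lie over $\Mod\Gamma_g$, then these objects form a \emph{primary family}. A \emph{family} of $\PP$ is the essential image of a primary family of a problem obtained from $\PP$ by finitely many basic reductions.
\end{definition}

So a family $\FF$ is a full subcategory equipped with a representation equivalence $\pi:\FF\to\Mod\Gamma_g$, for some order $\Gamma$ and some $g$. Finite objects correspond to modules of finite length. By lemma \ref{reduce}, the endolength of $\pi X$ is at most $\ell(X)$.

A \emph{curve} $C$ consists of a finitely generated projective $P$ and a polynomial $\nabla_0+zu_1+\dots+z^ru_r$, where $\nabla_0$ is a connection on $P$ and $u_i\in\Hom_R(P,P\otimes H)$. For each $k$-free $k[z]$-module $V$ it defines an object $C(V)$ on $V\otimes_kP$.

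\begin{lemma}\label{family}
For each family $\pi:\FF\to\Mod\Gamma_g$ there is a curve $C$ with the following properties. Here $L=\Gamma\oplus\Hom_{\kappa[z]}(\Gamma,\kappa[z])$.
\begin{enumerate}
\item If $g$ is invertible on $V$, then $C(V)\in\FF$ and $\pi C(V)\simeq V\otimes_{k[z]}L$.
\item Let $X\in\FF$, and let $V$ lift the $\kappa[z]$-module $\pi X$. Then there are morphisms $X\to C(V)$ and $C(V)\to X$ that are split injective and split surjective, respectively, on the underlying projectives.
\item Let $p\in\kappa[z]$ be irreducible and prime to $g$, and put $V_i=k[z]/(p^i)$. There is a constant $b$ such that each $C(V_i)$ has at most $b$ indecomposable summands, and such that for all $n$ the ring $\End\bigoplus_{i\le n}C(V_i)$ has Loewy length at most $bn$ and simple factors of length at most $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reductions carry curves to curves and preserve all three properties. So we may assume that $\FF$ is primary.

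The module $L$ is finitely generated and torsion-free over $\bar R[z]$, which is a product of principal ideal domains. Hence $L=\bar P[z]$ for a finitely generated $\bar R$-module $\bar P$, and the $T$-structure of $L$ is a polynomial connection. Lift $\bar P$ and the coefficients of this connection. This gives $C$ and part 1.

Any $\Gamma$-module $U$ is a quotient of $U\otimes_{\kappa[z]}\Gamma$ and a submodule of $\Hom_{\kappa[z]}(\Gamma,U)$. Since $\pi$ is full, part 2 follows.

For part 3 we may work in $\Mod\Gamma$, because the kernel of $\pi$ is nilpotent. The $p$-adic completion of $L$ is a finite sum of indecomposable projectives $L_\alpha$. Each $L_\alpha/p^iL_\alpha$ is uniserial. Its top does not depend on $i$, and its length is proportional to $i$. This bounds the number of summands, their multiplicities and their residue division rings.

For a map between uniserial modules, consider the sum of the lengths of its kernel and its cokernel. This number is additive on non-zero composites, and it is positive for non-isomorphisms. So a non-zero composite of non-isomorphisms between uniserial modules of length at most $l$ has fewer than $2l$ factors. This bounds the Loewy length.
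\end{proof}

\subsection{The statement and the set-up of the induction}

\begin{theorem}\label{problems}
Let $\PP$ be a problem that is not wild, and let $d\ge0$. There are a finite object $X_0$ and families $\FF_1,\dots,\FF_r$ such that every object of weight at most $d$ is isomorphic to $Y_0\oplus Y_1\oplus\dots\oplus Y_r$ with $Y_0\in\Add X_0$ and $Y_i\in\FF_i$.
\end{theorem}

The proof ends in section 4.4. We may assume that $\PP$ is basic. We use induction on $d$ and, for fixed $d$, on the least $m$ with $H_m=0$. The case $d=0$ is trivial. For $m=0$ the objects are just the projective $R$-modules. So let $d,m\ge1$, and keep the notation of section 4.1.

For $0\ne g\in\kappa[z]$ let $\XX_g$ be a set of representatives of the indecomposable $T$-modules of endolength at most $d$ that are not $\Gamma_g$-modules. These are modules over Dynkin components, preprojective or preinjective modules over Euclidean components, modules in the chosen tubes, and $\Gamma$-modules annihilated by $g^d$. In the first three classes only finitely many residue division rings occur, so bounded endolength means bounded length. Hence $\XX_g$ is a finite set of modules of finite length. By (F1), every $T$-module of endolength at most $d$ is the direct sum of a module in $\Add\XX_g$ and a $\Gamma_g$-module.

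\medskip\noindent\emph{A filtration of the tops.}
Call a $T$-module \emph{admissible} if it is the direct sum of a module in $\Add\XX_1$ and a $\Gamma$-module. Write it as $U_1\oplus U_2\oplus U_3$. Here $U_1$ is preinjective over the Euclidean components, $U_2$ consists of the $\Gamma$-module and the summands in the chosen tubes, and $U_3$ is the rest.

There are no non-zero maps in either direction between a $\Gamma$-module and a chosen tube, by (F4) and the Auslander--Reiten formula. Over a Euclidean component, every non-zero preinjective module receives a non-zero map from the tube, and every non-zero preprojective module has a non-zero map to it. It follows that the filtration
\[0\subseteq U_1\subseteq U_1\oplus U_2\subseteq U_1\oplus U_2\oplus U_3\]
is functorial. We write $\gr_1,\gr_2,\gr_3$ for its factors. We also see:
\begin{equation}\label{cross}
\text{maps between }\Mod\Gamma_g\text{ and }\Add\XX_g\text{, in either direction, vanish on all }\gr_a .
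\end{equation}

\medskip\noindent\emph{A filtration of the bimodule.}
Let $\CC_0$ be the following category. Its objects are the objects of $\PP$ with admissible top. Its morphisms are the $R$-linear maps $f$ with $\partial f\in H_1(X,Y)$. Then $H_1(-,-)$ is a bifunctor on $\CC_0$, and
\[H_s(X,Y)/H_{s+1}(X,Y)=\Hom_{\bar R}(\bar X,\bar Y\otimes H_s/H_{s+1}).\]
The right side is exact in $\bar X$ and $\bar Y$. So there is a chain of sub-bifunctors
\[H_1(-,-)=\Phi_0\supseteq\Phi_1\supseteq\dots\supseteq\Phi_t=0\]
whose factors have the form
\begin{equation}\label{factor}
(\Phi_j/\Phi_{j+1})(X,Y)=\Hom_{\bar R}(\gr_a\bar X,\ \gr_b\bar Y\otimes H_s/H_{s+1}).
\end{equation}
The group $\Phi_j(X,Y)$ depends only on the underlying projectives and the filtrations of their tops. Its formation is compatible with arbitrary direct sums. Let $\II$ be the ideal of those morphisms of $\CC_0$ that vanish on all $\gr_a$. It is nilpotent, and
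\begin{equation}\label{deeper}
\II\,\Phi_j+\Phi_j\,\II\subseteq\Phi_{j+1}.
\end{equation}

Let $\CC_j$ be the subcategory of $\CC_0$ with the same objects and with the morphisms $f$ such that $\partial f\in\Phi_j$. Bijective morphisms of $\CC_j$ are isomorphisms. The weight in $\CC_j$ is measured over the endomorphism ring in $\CC_j$, so it is non-decreasing in $j$. The last category $\CC_t$ is a full subcategory of the category of $\PP$, and it contains all objects of weight at most $d$.

\begin{lemma}\label{hypothesis}
For all $g$ and $j$, the objects of $\CC_j$ over $\Add\XX_g$ form the category of a basic problem that is not wild. The conclusion of theorem \ref{problems} holds for those among them whose weight in $\CC_j$ is at most $d$.
\end{lemma}

\begin{proof}
Lift the modules in $\XX_g$ to objects $X_i$, and let $X$ be their sum. The problem in question is the quotient $(R_X,H_X/\Phi_j(X,X),\partial)$ of the reduction at $X$ along $H_1$. It is not wild by lemma \ref{inherit}.

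As in lemma \ref{reduce}, an object has weight $\sum c_i\ell_i$ in $\CC_j$ and weight $\sum\ell_i$ in the new problem. Here $c_i$ is the endolength of $\bar X_i$. If $\ell_i\ne0$ for some $i$ with $c_i\ge2$, the new weight is at most $d-1$. These objects are covered by the induction on $d$.

The remaining objects belong to the analogous problem for $X'=\bigoplus_{c_i=1}X_i$. If $c_i=1$, then $\bar X_i$ equals its socle and so is simple. Hence the radical of $R_{X'}$ consists of the maps with zero top. Such maps send $H_s(X',X')$ into $H_{s+1}(X',X')$ from either side. So this problem has a smaller $m$, and the induction on $m$ applies.
\end{proof}

It remains to separate the $\Gamma_g$-part from the rest. We do this one layer at a time.

\begin{proposition}\label{split}
There are non-zero polynomials $g_0\mid g_1\mid\dots\mid g_t$ such that the following holds in $\CC_j$.
\begin{enumerate}
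\item[$(a_j)$] The functor $\pi$ is full on the objects over $\Mod\Gamma_{g_j}$.
\item[$(b_j)$] Every object of weight at most $d$ is the direct sum of an object over $\Add\XX_{g_j}$ and an object over $\Mod\Gamma_{g_j}$.
\end{enumerate}
\end{proposition}

For $j=0$ any $g_0$ will do, because $\pi$ is full on $\CC_0$. We choose $g_0$ so that all tubes of $\Gamma_{g_0}$ are homogeneous. Note also that $(a_j)$ and $(b_j)$ remain true if $g_j$ is replaced by a multiple. Indeed, by $(a_j)$ every decomposition of a $\Gamma_{g_j}$-module lifts to $\CC_j$.

\subsection{A lemma about two curves}

Assume $(a_j)$ and $(b_j)$ for some $j<t$. Call a pair $(X,Y)$ \emph{clean} if every element of $\Phi_j(X,Y)$ is congruent modulo $\Phi_{j+1}$ to $\partial\varphi$, for some morphism $\varphi$ of $\CC_j$ that lies in $\II$.

For such a $\varphi$, and for morphisms $\iota,\sigma$ of $\CC_j$, formula (\ref{deeper}) gives
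\[\partial(\sigma\varphi\iota)\equiv\sigma(\partial\varphi)\iota\pmod{\Phi_{j+1}}.\]
So cleanness is preserved by isomorphisms and finite direct sums in $\CC_j$. By (\ref{factor}), it also passes from $(X',Y')$ to $(X,Y)$ whenever there are morphisms $X\to X'$ and $Y'\to Y$ in $\CC_j$ that are injective and surjective, respectively, on all $\gr_a$.

\begin{lemma}\label{key}
There is a non-zero multiple $g$ of $g_j$ with the following property. Let $X$ lie over $\Mod\Gamma_g$. Let $Y$ either lie over $\Mod\Gamma_{g_j}$ or have weight at most $d$ in $\CC_j$. Then $(X,Y)$ and $(Y,X)$ are clean.
\end{lemma}

\begin{proof}
We treat the pairs $(X,Y)$. The other direction is symmetric.

\emph{Step 1: passage to curves.} By $(a_j)$, the proof of lemma \ref{family} applies in $\CC_j$ to the objects over $\Mod\Gamma_{g_j}$. Let $C$ be the resulting curve.

By $(b_j)$ and lemma \ref{hypothesis}, we may assume that $Y$ belongs to one of finitely many classes. These are the objects over $\Mod\Gamma_{g_j}$, a class $\Add X_0$, and some families of the problem in lemma \ref{hypothesis}. Each of these families has a curve. Lifting its coefficients gives a curve of $\PP$ that is constant modulo $H_1$.

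By lemma \ref{family} and the remarks above, it is enough to treat the pairs $(C(V),C'(V'))$. Here $C'$ is one of finitely many curves, in a variable $z'$, and a certain polynomial $g'(z')$ is invertible on $V'$. There are two cases. Either $C'=C$ and $g'=g_j$, or all $C'(V')$ lie over $\Add\XX_{g_j}$. We include the class $\Add X_0$ by putting $C'(V')=V'\otimes_kX_0$. For this class, omit $z'$, $g'$ and $p'$ in what follows, and put $V'_n=k$.

Let $P$ and $P'$ be the projectives of the two curves, and put $S=k[z,z']$. The polynomial connections define an $S$-linear map
\[\partial:\Hom_R(P,P')\otimes_kS\to\Hom_R(P,P'\otimes H)\otimes_kS .\]
Tensoring it with the $S$-module $\Hom_k(V,V')$ gives the map $\partial$ of the pair $(C(V),C'(V'))$. The filtrations of the tops are constant along both curves. So there is a $k$-submodule $\Psi$ of $\Hom_R(P,P'\otimes H)$ such that
\[\Phi_j(C(V),C'(V'))=\Psi\otimes_k\Hom_k(V,V').\]
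Let $E$ be the cokernel of the $S$-linear map, and let $N\subseteq E$ be the image of $\Psi\otimes S$.

\emph{Step 2: the localization of $N$ at $g_j(z)g'(z')$ has finite length.} Suppose not. Then $N_{\mathfrak n}$ has infinite length for some maximal ideal $\mathfrak n$ of $S$ that does not contain $g_jg'$. This ideal contains polynomials $p(z)$ and $p'(z')$ that are irreducible over $\kappa$. Put
\[\mathfrak a=(p,p'),\qquad V_i=k[z]/(p^i),\qquad V'_n=k[z']/(p'^{\,n}).\]
Then $\Hom_k(V_i,V'_n)\simeq S/(p^i,p'^{\,n})$. Hence $\Ext(C(V_i),C'(V'_n))=E/(p^i,p'^{\,n})E$, and the image of $\Phi_j$ in this group is the image of $N$.

By the Artin--Rees lemma there is a number $c$ with $N\cap\mathfrak a^iE\subseteq\mathfrak a^{i-c}N$ for all $i\ge c$. So for $c\le i\le n$ the image of $N$ maps onto $N/\mathfrak a^{i-c}N$. By Nakayama's lemma the chain of the $\mathfrak a^iN_{\mathfrak n}$ is strictly decreasing. Thus the image has length at least $i-c$.

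Now consider the finite object
\[Z=C'(V'_n)\oplus\bigoplus_{i\le n}C(V_i).\]
Let $\Lambda$ be its endomorphism ring in $\CC_j$, and let $\varepsilon$ be the projection onto the first summand. The problem $(\Lambda,\Phi_j(Z,Z),\partial)$ arises from $\PP$ by two reductions, first along $H_1$ and then along $\Phi_j(Z,Z)$. So it is not wild. We have just shown that
\begin{equation}\label{quadratic}
|\varepsilon\Phi_j(Z,Z)/\varepsilon\,\partial(\Lambda)|\ \ge\ \sum_{i=c}^n(i-c).
\end{equation}

By part 3 of lemma \ref{family}, the lengths of the simple factors of $\Lambda$ and the length of $\varepsilon(\Lambda/\rad\Lambda)$ are bounded independently of $n$. Moreover the two corners $\varepsilon\Lambda\varepsilon$ and $(1-\varepsilon)\Lambda(1-\varepsilon)$ have Loewy lengths $O(n)$. The Loewy length of $\Lambda$ is at most the sum of these two. Indeed, a chain of radical maps between indecomposable summands with non-zero composite visits each corner at most as often as the Loewy length of that corner.

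Proposition \ref{inequality}, with $I=\rad\Lambda$, now shows that the left side of (\ref{quadratic}) is $O(n)$. This is a contradiction.

\emph{Step 3: conclusion.} By step 2 there are a monic multiple $g(z)$ of $g_j$ and an exponent $e$ such that $h=g(z)g'(z')^e$ annihilates $N$. Since there are only finitely many curves $C'$, one $g$ works for all of them.

Let $u\in\Psi$. Then $hu=\partial\varphi$ for some $\varphi\in\Hom_R(P,P')\otimes S$. Suppose that $g$ is invertible on $V$ and that $g'$ is invertible on $V'$. For $v\in\Hom_k(V,V')$ we obtain
\[u\otimes v=\partial(\varphi\otimes h^{-1}v).\]
In particular $\varphi\otimes h^{-1}v$ is a morphism of $\CC_j$. It remains to show that it lies in $\II$.

If $C'(V')$ lies over $\Add\XX_{g_j}$, this follows from (\ref{cross}). So let $C'=C$. The top $\bar\varphi$ is a $\kappa[z,z']$-linear and $T$-linear map between two $\Gamma$-modules that are free over $\kappa[z,z']$. It is therefore $\Gamma$-linear. The central element of $\Gamma$ acts as $z$ on its source and as $z'$ on its target. Hence $(z-z')\bar\varphi=0$, and so $\bar\varphi=0$.
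\end{proof}

\subsection{The end of the induction}

Let $g_{j+1}$ be the polynomial $g$ of lemma \ref{key}.

We prove $(a_{j+1})$. A map between the tops of two objects over $\Mod\Gamma_g$ lifts to a morphism $f$ of $\CC_j$. By cleanness, $\partial f\equiv\partial\varphi$ modulo $\Phi_{j+1}$ for some $\varphi\in\II$. The two tops are equal to their $\gr_2$, so $\bar\varphi=0$. Thus $f-\varphi$ is a lift in $\CC_{j+1}$.

We prove $(b_{j+1})$. Let $Y=(P,\nabla)$ have weight at most $d$ in $\CC_{j+1}$, and hence in $\CC_j$. In $\CC_j$ it is isomorphic to $Y'\oplus Y''$, with $Y'$ over $\Add\XX_g$ and $Y''$ over $\Mod\Gamma_g$. We identify the underlying projectives. Then $\nabla$ differs from the diagonal connection by an element of $\Phi_j$. Let $u$ be the off-diagonal part of this element.

The pairs $(Y',Y'')$ and $(Y'',Y')$ are clean. So there is a $\varphi\in\II$ with $\partial\varphi\equiv u$ modulo $\Phi_{j+1}$. By (\ref{deeper}), it does not matter which of the two connections is used to compute $\partial\varphi$. Regard the bijection $1+\varphi$ as a map from $(P,\nabla)$ to $(P,\nabla-u)$. Its differential is
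\[\partial\varphi-u-u\varphi\in\Phi_{j+1}.\]
So it is an isomorphism in $\CC_{j+1}$. Since $\nabla-u$ is diagonal, $(b_{j+1})$ follows.

This proves proposition \ref{split}. Now take $j=t$. By $(a_t)$, the objects over $\Mod\Gamma_{g_t}$ form a primary family of $\PP$. The problem of lemma \ref{hypothesis} is a basic reduction of $\PP$, so its families are families of $\PP$. Theorem \ref{problems} now follows from $(b_t)$ and lemma \ref{hypothesis}. \qed

\subsection{A supplement on self-extensions}

\begin{lemma}\label{selfext}
In theorem \ref{problems} one can choose $X_0$ with the following additional property. Let $Y$ be finite of weight at most $d$. Let $X$ be an indecomposable summand of $Y$ that is not a summand of $X_0$. Then there is a non-zero $\xi\in\Ext(X,X)$ such that $f\xi=0$ for all radical morphisms $f:X\to Y$.
\end{lemma}

\begin{proof}
We follow the same induction. Put $g=g_t$ and write $Y=Y'\oplus Y''$ as in $(b_t)$. Consider two summands of $Y$, one of which lies over $\Mod\Gamma_g$. Applying lemma \ref{key} for all $j$ shows that $H_1(-,-)$ has zero image in the $\Ext$-groups between them.

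Suppose $X$ is a summand of $Y''$. Then $\Ext(X,X)=\Ext^1_T(\bar X,\bar X)$ and $\Ext(X,Y)=\Ext^1_T(\bar X,\bar Y)$, by lemma \ref{reduce}. The module $\bar X$ lies in a homogeneous tube. Let $\xi$ be the class of its almost split sequence. If $f$ is radical, then so is $\bar f$. This follows from $(a_t)$ and the fact that $\bar X$ is not a summand of $\bar Y'$. Hence $f\xi=0$.

Suppose $X$ is a summand of $Y'$. By the induction in lemma \ref{hypothesis}, apart from finitely many $X$, there is a non-zero class $\xi$ in the reduced problem that is killed by all radical maps to $Y'$. By lemma \ref{reduce} it is a non-zero element of $\Ext(X,X)$, represented in $H_1(X,X)$. So it is also killed by all maps to $Y''$.
\end{proof}

\section{The dichotomy for Artin algebras}

\subsection{The main statements and their history}

Drozd \cite{Dr} proved the tame--wild theorem over algebraically closed fields. In the same setting, Crawley-Boevey showed that almost all indecomposables of a given dimension over a tame algebra are fixed by the Auslander--Reiten translation $\tau$ \cite{CB1}. He also characterized tameness by generic modules \cite{CB3}.

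This characterization makes sense for every Artin algebra. The algebra is \emph{generically tame} if it has only finitely many generic modules of each endolength. It is \emph{generically wild} if the endomorphism ring of some generic module satisfies no polynomial identity. Crawley-Boevey conjectured that every Artin algebra has exactly one of these two properties \cite{CB4}.

The later work known to us needs a separability hypothesis. Kasjan \cite{Ka} studied generic modules under separable base change. Bautista, P\'erez and Salmer\'on parametrized the modules over generically tame algebras over perfect fields \cite{BPS1}. They also obtained a version of Bongartz's embedding theorem over perfect fields \cite{BPS2}. Over an imperfect field, base change does not preserve the representation type. For example, a purely inseparable field extension of $k$ can become a wild local algebra over $\bar k$. Over a ring such as $\mathbb Z/p^2$ there is no ground field at all.

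\begin{theorem}\label{main}
Let $A$ be an Artin $k$-algebra. Then exactly one of the following two cases occurs.

\smallskip\noindent\emph{The tame case.} For every $d$ the following holds.
\begin{enumerate}
\item[(T1)] There are finitely many orders $\Gamma_i$, full subcategories $\FF_i$ of the category of maps between projective $A$-modules, and representation equivalences $\FF_i\to\Mod\Gamma_i$. Under these equivalences, maps between finitely generated projectives correspond to modules of finite length. With finitely many exceptions, the minimal presentation of every indecomposable $A$-module of endolength at most $d$ lies in some $\FF_i$.
\item[(T2)] There are only finitely many generic modules $G$ of endolength at most $d$. For each of them, $\End G/\rad\End G$ is finite-dimensional over a central subfield $\kappa(z)$.
\item[(T3)] All but finitely many indecomposable modules $M$ of finite length and of endolength at most $d$ satisfy $\tau M\simeq M$.
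\end{enumerate}

\noindent\emph{The wild case.}
\begin{enumerate}
\item[(W1)] There are a ring $F=\tilde K\xy$ as in section 3.1 and an $F$-$A$-bimodule $M$, finitely generated over $F$, with the following properties for all $k$-free $F$-modules $V$ and $V'$. If $\bar V$ is indecomposable, then so is $V\otimes_FM$. If $V\otimes_FM\simeq V'\otimes_FM$, then $\bar V\simeq\bar V'$.
\item[(W2)] There are infinitely many generic modules of the same endolength.
\item[(W3)] There is a generic module whose endomorphism ring satisfies no polynomial identity.
\end{enumerate}
\end{theorem}

\begin{corollary}
Every Artin algebra is either generically tame or generically wild, and not both.
\end{corollary}

The endolength of a module is at most its length over $k$. So (T1) and (T3) apply in particular to the modules of any given length. In (T1) the functors go to the module categories of the orders, because an order need not lift modulo a nilpotent ideal. For the same reason, (W1) uses lifts of the $K\xy$-modules. Over a field no lifts are needed; see section 6.

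Over algebraically closed fields, Chen, Chen, Wen and Xia \cite{CCWX} showed that the analogue of (T3) characterizes tameness. We do not consider this converse.

For the proof, let $\PP_A$ be the following problem. Take $R=A\times A$ and $\delta=0$. Take $H=A$, where one factor of $R$ acts from the left and the other from the right. The objects are the maps $P_1\to P_0$ between projective $A$-modules. We call the objects $P\to0$ and $1:P\to P$, with $P$ indecomposable, \emph{trivial}. An object without trivial summands is a minimal presentation. On these objects the cokernel functor is a representation equivalence onto $\Mod A$.

Clearly (T2) and (W2) exclude each other. We show that the tame case occurs if $\PP_A$ is not wild, and that the wild case occurs otherwise.

\subsection{The proof in the tame case}

Suppose $\PP_A$ is not wild. Let $X$ be the minimal presentation of a module $M$. Its top is the sum of $M\otimes_AA/\rad A$ and $\Tor^A_1(M,A/\rad A)$. As an $\End M$-module, this is a subquotient of $M^c$ for a constant $c$ that depends only on $A$. So $\ell(X)$ is at most $c$ times the endolength of $M$. Hence (T1) follows from theorem \ref{problems}.

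If $M$ is generic, then $X$ lies in one of the families, and $\pi X$ is a generic module over the corresponding order. The description at the end of section 2.1 gives (T2).

For (T3), let $M$ be indecomposable of finite length and of endolength at most $d$. The module $\tau M$ is the kernel of $\nu P_1\to\nu P_0$, where $\nu$ is the Nakayama functor. Its endolength is therefore bounded in terms of $d$. Let $X'$ be its minimal presentation, and apply lemma \ref{selfext} to $X\oplus X'$. Apart from finitely many $M$, we get a non-zero $\xi\in\Ext(X,X)$ that is killed by all radical maps $X\to X'$.

For a finite object $Y$ with cokernel $N$ there is a natural isomorphism
\[\Ext(X,Y)=\operatorname{Coker}\big(\Hom(P_0,N)\to\Hom(P_1,N)\big)\simeq D\Hom(N,\tau M),\]
where $D$ is the usual duality. Choose $f:M\to\tau M$ with $\xi(f)\ne0$. A lift of $f$ to $X\to X'$ does not kill $\xi$, so it is not radical. Hence $f$ is an isomorphism.

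\subsection{The proof in the wild case}

Suppose $\PP_A$ is wild, with data $W$ and $\rho$. We first remove the trivial summands.

Let $e$ be an idempotent of some $V\otimes W$ whose image is a trivial object. Then the image of $\rho(e)$ is a non-zero summand of $\bar V$. Its isomorphism class depends only on the trivial object, because $\rho$ respects composition. So only finitely many $\bar F$-modules arise in this way.

The functors of (F5), with $x_3=\dots=x_n=0$, are full embeddings of $\Mod\bar F$ into itself, and they lift to $F$. Their images are closed under summands. For distinct $n$ these images have no non-zero module in common, as the Jordan blocks of $x$ show. So one of these embeddings avoids the finitely many modules above. After composing with it, we may assume that every $V\otimes W$ is a minimal presentation.

Let $M$ be the cokernel of $W$. The map $\rho$ sends non-trivial idempotents to non-trivial idempotents, and isomorphisms to isomorphisms. This gives (W1).

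Now let $V$ be a $k$-free ring with a $k$-algebra homomorphism $F\to V$. Assume that $\bar V$ is a division ring of infinite dimension over $\kappa$, and that it is generated as a division ring by the image of $\bar F$. Then $\End_{\bar F}\bar V=\bar V$, and all these endomorphisms lift to $V$. So $G=V\otimes_FM$ has a local endomorphism ring with residue ring $\bar V$. The length of $G$ over $V$ is at most $|k|$ times the number of generators of $M$ over $F$. Hence $G$ is generic, and its endolength is bounded independently of $V$.

For (W2), let $V$ be the localization of $\tilde K[t]$ at the prime ideal generated by $\mm$. Put $x=t$ and $y=t^n$. Different values of $n$ give non-isomorphic modules $\bar V$.

For (W3), let $O$ be the localization of $\tilde K[t_i\mid i\in\mathbb Z]$ at the prime ideal generated by $\mm$. It is artinian. Let $\sigma$ be the automorphism with $\sigma t_i=t_{i+1}$. The noetherian ring $O[y;\sigma]$ is flat over $k$, and it is a domain modulo $\mm$. So every element that is non-zero modulo $\mm$ is regular. By Small's theorem \cite[4.1.4]{MR}, the ring has a classical ring of quotients $V$. This ring is flat over $k$, hence free. Put $x=t_0$. Then $\bar V$ is the division ring of fractions of $K(t_i\mid i\in\mathbb Z)[y;\sigma]$. It is generated by $K$, $x$ and $y$. It has infinite dimension over its centre, because $\sigma$ has infinite order. So it satisfies no polynomial identity.

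This completes the proof of theorem \ref{main}. \qed

\section{Representation embeddings over an arbitrary field}

\subsection{The statement}

From now on $k=\kappa$ is a field.

\begin{theorem}\label{field}
For a finite-dimensional $k$-algebra $A$ the following conditions are equivalent. In each of them $K$ denotes a suitable finite extension of $k$.
\begin{enumerate}
\item $A$ is not generically tame.
\item There is a $K\xy$-$A$-bimodule, free of finite rank over $K\xy$, that induces a representation embedding $\Mod K\xy\to\Mod A$.
\item There is such a bimodule that induces a representation embedding on the finite-dimensional modules.
\item There is a $K[x,y]$-$A$-bimodule, finitely generated over $K[x,y]$, whose fibres at the maximal ideals are indecomposable and pairwise non-isomorphic over $A$.
\end{enumerate}
\end{theorem}

One cannot always take $K=k$. Let $k=\mathbb R$ and let $A$ be a $\mathbb C$-algebra. The quaternions $\mathbb H$ form a simple $\mathbb R\xy$-module. The ring $\mathbb H\otimes\mathbb C\simeq M_2(\mathbb C)$ acts on its image under any $\mathbb R$-linear functor to $\Mod A$, so this image is not indecomposable.

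The implications $2\Rightarrow3\Rightarrow4$ are clear.

\subsection{Making the bimodule free}

We prove $1\Rightarrow2$. Take $M$ from (W1). It has all the required properties except freeness over $F=K\xy$.

Present $M$ over $F$ by $s$ generators and a relation matrix of inner rank $r$. For every finite-dimensional $V$ we then have
\[\dim_KV\otimes M\ge(s-r)\dim_KV.\]
Let $\mathcal V$ be the class of those $V$ for which equality holds. It is closed under summands. By right exactness it is also closed under extensions, and $-\otimes M$ is exact on it.

By the Amitsur--Cohn specialization lemma \cite[\S7.8]{Co}, there is an $n\ge3$ such that the relation matrix has rank $rn$ on a non-empty open set of pairs of $n\times n$ matrices over $\bar K$. This open set contains infinitely many non-isomorphic simple modules. Each of them is defined over a finite extension of $K$. Restricted to $F$, it becomes a sum of copies of a simple module in $\mathcal V$ of dimension at least $n$. So $\mathcal V$ contains two non-isomorphic simple modules, of dimensions $u,u'\ge3$.

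The space $\Ext^1_F$ between these two modules has dimension $uu'$. Their endomorphism rings have dimensions at most $u$ and $u'$. So the product of the two dimensions of this bimodule is at least $9$, and the algebra $B$ of (F6) is strictly wild.

The composite $\Mod B\to\Mod F\to\Mod A$ is given by a finite-dimensional bimodule. It is exact on finite-dimensional modules, so this bimodule is projective over $B$. Now compose with the full embedding $\Mod K'\xy\to\Mod B$ of (F3). The resulting bimodule is finitely generated projective over $K'\xy$, and hence free. Its functor still preserves indecomposability and reflects isomorphism classes.

\subsection{Excluding two parameters}

For $4\Rightarrow1$, choose a finite free presentation of the bimodule over $K[x,y]\otimes_kA$. Each fibre is the sum of an indecomposable minimal presentation and of trivial objects. So the next lemma shows that $\PP_A$ is wild, and then (W2) holds.

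\begin{lemma}
Let $Z$ be a finitely generated commutative $k$-domain of dimension at least two. Let $X_*$ be a finite object of a problem $\PP$. Let $Y$ be a $Z$-$R$-bimodule, finitely generated over $Z$, with a $Z$-linear connection. Assume that for every maximal ideal $v$ the fibre $Y_v$ is the sum of an object in $\Add X_*$ and an indecomposable object $Y'_v$. If the $Y'_v$ are pairwise non-isomorphic, then $\PP$ is wild.
\end{lemma}

\begin{proof}
We may invert any non-zero element of $Z$. By generic freeness we can therefore assume that any finite number of kernels, cokernels and $\Tor$-groups are free over $Z$ and commute with the passage to fibres.

We first show that the hypothesis passes to reductions. Suppose that, for a dense set of $v$, the fibre $Y_v$ belongs to the reduction at $X$ along $H'$. Let $Q$ be the $Z$-$R_X$-bimodule of morphisms $X\to Y$ modulo $H'$. Consider the module $\Tor_1^{R_X}(Q,R_X/\rad R_X)$, together with the kernels and cokernels of
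\[Q\otimes_{R_X}X\to Y\qquad\text{and}\qquad Q\otimes_{R_X}H_X\to H'(X,Y).\]
They vanish on a dense set of fibres, so we may assume that they are zero. Then $\partial$ is a $Z$-linear connection on $Q$, and each fibre $Q_v$ is an object that corresponds to $Y_v$. So $Q$ satisfies the hypothesis for the reduction. In particular we may assume that $\PP$ is basic.

Suppose that $\PP$ is not wild. The weights of the $Y_v$ have a common bound $d$. We derive a contradiction by the induction on $d$ and $m$ of section 4.2. For $d=0$ or $m=0$ this is clear. Choose a multiple $g$ of $g_t$ such that every summand of $X_*$ that occurs in some $Y_v$ lies over $\Add\XX_g$.

Assume first that $Y_v$ lies over $\Add\XX_g$ for a dense set of $v$. Pass to the corresponding reduction. We may assume that the same idempotents occur in all fibres. As in lemma \ref{hypothesis}, either $d$ decreases, or we can restrict to the simple modules in $\XX_g$ and $m$ decreases. The induction gives a contradiction.

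Otherwise, by $(b_t)$, we may assume that every $Y'_v$ lies over $\Mod\Gamma_g$. Its top is then annihilated by a power of an irreducible polynomial $q_v\in k[z]$ prime to $g$. By $(a_t)$ and the bound on the weights, each polynomial occurs for only finitely many $v$.

Let $C$ be the curve of this primary family. For a $T$-module $U$, let $E(U)$ be the cokernel of the $k[z]$-linear map $\partial$ that is formed from the top of $C$ and from $U$, as in lemma \ref{key}. Thus
\[E(U)/qE(U)=\Ext^1_T(L/qL,U).\]
In particular, $E(\bar Y'_v)$ is non-zero and is annihilated by a power of $q_v$. Let $h$ be a non-zero polynomial that annihilates the torsion of $E(\bar X_*)$. After localizing $Z$, we may assume that all $q_v$ are prime to $h$.

The $Z[z]$-module $E(\bar Y)$ is finitely generated, and its fibres over $Z$ are the $E(\bar Y_v)$. Let $r$ be its generic rank. After a further localization, every $E(\bar Y_v)$ has rank $r$ over $(Z/v)[z]$.

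Consider the set of geometric points $(\lambda,v)$ of $\operatorname{Spec}Z[z]$ at which $h(\lambda)\ne0$ and the fibre of $E(\bar Y)$ has dimension greater than $r$. This set is constructible. It projects onto $\operatorname{Spec}Z$, because $E(\bar Y_v)$ has non-zero $q_v$-torsion. So it has dimension at least two. On the other hand, each of its points satisfies $q_v(\lambda)=0$. So its projection to the $\lambda$-line has finite fibres, and it has dimension at most one. This is the desired contradiction.
\end{proof}

\end{document}
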